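\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}
\usepackage[small]{titlesec}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\area}{\mathrm{area}}

\title{The birthday problem for closed geodesics\\ on every hyperbolic surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We show that on every closed hyperbolic surface of genus $g$, all but a small proportion of the closed geodesics of length at most $L$ intersect themselves once $L$ is a large multiple of $\sqrt g$. This proves a conjecture of Dozier and Sapir, without their hypotheses on the spectral gap and the systole. The main tool is a Birman--Series theorem whose constants do not depend on the surface.
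\end{abstract}

\section*{Introduction}

Birman and Series \cite{BS} discovered that simple geodesics on a hyperbolic surface are sparse. In terms of counting, let $X$ be a closed orientable hyperbolic surface of genus $g$, let $N(X,L)$ be the number of oriented primitive closed geodesics on $X$ of length at most $L$, and let $N_s(X,L)$ be the number of these that are simple. The first grows like $e^L/L$ and the second like a multiple of $L^{6g-6}$ \cite{Mir08}, so that
\[
\frac{N_s(X,L)}{N(X,L)}\longrightarrow 0\qquad\text{as }L\to\infty .
\]
The \emph{birthday problem} for geodesics asks at what length this ratio becomes small. Explicit polynomial bounds for $N_s$, such as Parlier's \cite{Par}, have degree of order $g$ and give no information at lengths below $g$.

Lipnowski and Wright \cite{LW} conjectured that on a Weil--Petersson random surface the transition occurs at length $\sqrt g$. Wu and Xue \cite{WX} proved this. With probability tending to $1$, the ratio is close to $1$ when $\log g\le L=o(\sqrt g)$, and is less than $g/L^2$ when $L/\sqrt g\to\infty$. Their proof averages over moduli space.

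For individual surfaces, the best result has been that of Dozier and Sapir \cite{DS}. If $X$ has spectral gap at least $\delta$ and systole at least $s_0$, then the ratio is at most $\varepsilon$ for $L>c(\delta,s_0,\varepsilon)\sqrt g\log g$. They conjectured that the factor $\log g$ can be removed \cite[Conjecture 1.2]{DS}, and raised the possibility that both hypotheses can be removed too. There has been recent progress on the parallel question of Alon and Peres for non-backtracking walks on graphs: see Bencs et al.\ \cite{BGJ}, and Dozier \cite{Doz}, who obtains the square-root bound for regular graphs of fixed degree. These papers treat walks with a free endpoint rather than closed loops.

We prove the conjecture of Dozier and Sapir, with neither hypothesis. There are absolute constants $C,c>0$ such that, for every $X$ and every $L>0$,
\[
N_s(X,L)\le C\,\frac{g}{L^2}\,\exp\left(-\frac{cL^2}{g+L}\right)N(X,L).
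\]
By the theorem of Wu and Xue, the scale $\sqrt g$ cannot be lowered. We also show that for $2\le L\le c\sqrt g$ the maximum of $N_s(X,L)$ over moduli space has order exactly $ge^L/L^3$.

Our starting point is Huang's McShane-type identity for closed surfaces \cite{Hua}. Extending McShane's gap construction \cite{McS}, Huang sorts the geodesic rays from a point by their \emph{lassos}, the initial segments ending at the first self-intersection. Each pair of half-pants contributes intervals of directions, its \emph{spiral-angles}, in which rays are forced to form a lasso. He then uses a Birman--Series theorem to show that the gaps have full measure. We argue in the opposite direction: we show that such gaps occur at many scales around any simple geodesic, and deduce a Birman--Series theorem that is uniform in $X$. To locate the gaps we use a packing argument of the kind behind Kac's lemma \cite{Kac}, followed by a choice between the two directions of time. The proof in \cite{Doz} has this same two-step pattern. To pass from arcs to closed geodesics without a mixing hypothesis, we adapt the method of Nash \cite{Nash} and Grigor'yan \cite{Gri} for bounding heat kernels.

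Throughout, $C$ and $c$ are positive absolute constants that may change from line to line. The constants implicit in $\lesssim$, $\asymp$ and $O(\cdot)$ are absolute as well. We write $X=\Gamma\backslash\HH$, and identify sets and functions on $X$ with their $\Gamma$-invariant lifts. Their areas and norms are computed on $X$, while distances and balls are taken in $\HH$.

\section{A uniform Birman--Series theorem}

A \emph{geodesic} is a unit speed geodesic $\sigma:\mathbb R\to\HH$. It is \emph{simple} if, for every $\gamma\in\Gamma$, the images of $\sigma$ and $\gamma\sigma$ are equal or disjoint. Let $\cS$ be the family of simple geodesics. Given a $\Gamma$-invariant family $\cF$ of geodesics and times $s\le t$, consider the open sets
\[
Y(x)=\{y\in\HH:\ d(x,\sigma(s))<1\text{ and }d(y,\sigma(t))<1\text{ for some }\sigma\in\cF\},
\]
and define an operator on $L^2(X)$ by
\[
K[\cF;s,t]f(x)=e^{-(t-s)}\int_{Y(x)}f(y)\,dy .
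\]
Its value on the function $1$ measures the fraction of a ball about $x$ that can be reached by following $\cF$. We abbreviate $K[\cS;0,T]$ to $K_T$.

\begin{thm}\label{bs}
There is an absolute integer $D$ with the following property. Let $W\subset X$, let $V$ be the area of the open $D$-neighborhood of $W$, and let $T>0$. If $\cS_W$ is the family of simple geodesics with $\sigma([0,T])\subset W$, then
\[
\|K[\cS_W;0,T]\|\lesssim\exp\left(-\frac{cT^2}{V+T}\right).
\]
\end{thm}

Taking $W=X$ gives the following.

\begin{cor}\label{global}
For every $T>0$ we have $\|K_T\|\lesssim\exp\big(-cT^2/(g+T)\big)$.
\end{cor}

The proof has three steps.
\begin{enumerate}
\item Turn off sideways from a simple geodesic of length $T$ in $W$. For reasons of volume, most such detours leave $W$ or hit the geodesic again within a time $m$ of order $1+V/T$.
\item A detour that hits the geodesic produces a lasso in one of the two directions of time. The endpoints of geodesics in $\cS_W$ therefore avoid intervals of relative size $e^{-2m}$ at a definite proportion of all scales.
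\item A set with that many gaps has measure at most $Ce^{-cT/m}$.
\end{enumerate}

\subsection{Notation and proof}

For $\gamma\in\Gamma\setminus\{1\}$, with translation length $\ell\gamma$, put
\[
\rho_\gamma(x)=\sinh\frac{d(x,\gamma x)}2=\sinh\frac{\ell\gamma}2\,\cosh r,
\]
where $r$ is the distance from $x$ to the axis of $\gamma$. Note that $\rho_{\gamma^n}\ge|n|\rho_\gamma$. Let $\rho=\min(1,\min_\gamma\rho_\gamma)$, so that $\log\rho$ is $1$-Lipschitz. Call a primitive element of $\Gamma$, or its closed geodesic, \emph{short} if its length is at most $2\,\mathrm{arcsinh}\,1$. By the collar theorem \cite[Theorem 4.1.6]{Bus}, there are at most $3g-3$ unoriented short geodesics. Moreover, the thin part $\{\rho<1\}$ is a disjoint union of annuli $\{\rho_\beta<1\}/\langle\beta\rangle$ with $\beta$ short, on which $\rho=\rho_\beta$.

We record three consequences. First, at most $O(1/\rho(x))$ elements of $\Gamma$ move $x$ by at most $1/2$. Covering a ball by discs of radius $1/4$ then gives
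\begin{equation}\label{orbit}
\#\{\gamma\in\Gamma: d(x,\gamma y)\le r\}\lesssim e^r/\rho(x).
\end{equation}
Second, the area element of $\langle\beta\rangle\backslash\HH$ is $\ell\beta\,\cosh r\,dr\,ds$ with $s\in\mathbb R/\mathbb Z$. Thus $\{\rho_\beta<\eta\}/\langle\beta\rangle$ has area at most $4\eta$, and for $0<\eta\le\eta'$,
\begin{equation}\label{cyl}
\int_{\{\eta\le\rho_\beta\le\eta'\}/\langle\beta\rangle}\frac{dx}{\rho_\beta(x)}\lesssim1+\log\frac{\eta'}{\eta}.
\end{equation}
Summing over the annuli, we obtain for $\eta\le1$
\begin{equation}\label{thin}
\area\{\rho<\eta\}\lesssim g\eta,\qquad\int_{\{\rho\ge\eta\}}\frac{dx}{\rho(x)}\lesssim g\Big(1+\log\frac1\eta\Big).
\end{equation}
Third, if $\gamma$ is not a power of a short element, then a loop representing $\gamma$ cannot stay in the thin part. Hence
\begin{equation}\label{loop}
\rho(x)\ge e^{-d(x,\gamma x)/2}.
\end{equation}

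The operator $K=K[\cF;s,t]$ has the kernel
\[
K(x,y)=e^{-(t-s)}\,\#\{\gamma\in\Gamma:\gamma y\in Y(x)\}.
\]
Inequalities between operators will always mean pointwise inequalities between their non-negative kernels, and so imply the same inequalities between norms. The kernel is monotone and subadditive in $\cF$, and $K_T$ is symmetric. Since $Y(x)\subset B(x,t-s+2)$, both $K1$ and $K^*1$ are $O(1)$. Schur's test,
\[
\|K\|^2\le\|K1\|_\infty\,\|K^*1\|_\infty,
\]
then gives $\|K\|\lesssim1$. Finally, the disc $B(\sigma(u),1)$ has area greater than $1$, so
\begin{equation}\label{sub}
K[\cF;s,t]\le K[\cF;s,u]\,K[\cF;u,t]\qquad(s\le u\le t).
\end{equation}
In particular, $\|K[\cF;s,t]\|\lesssim\|K[\cF;s',t']\|$ whenever $[s',t']\subset[s,t]$.

Let $A_rf(x)$ be the average of $f$ over $B(x,r)$. Part (b) of the next lemma is an easy case of the maximal inequality of Nevo and Stein \cite{NS}.

\begin{lem}\label{avg}
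Let $r,T\ge1$.
\begin{itemize}
\item[(a)] If $Z=\{\rho<e^{-r}\}$, then $\|\mathbf 1_ZA_r\|\lesssim e^{-r/4}$.
\item[(b)] If $f\ge0$ and $f^*=\max\{A_nf:\ n\in\mathbb Z,\ T\le n\le3T\}$, then $\|f^*\|_2\lesssim\|f\|_2$.
\end{itemize}
\end{lem}

\begin{proof}
On any quotient of $\HH$, the operator $A_r$ is a function $h_r$ of the Laplacian. For $\lambda=a(1-a)$, the number $h_r(\lambda)$ is the average over a ball of radius $r$ of the radial function
\[
\omega_\lambda(s)=\frac1{2\pi}\int_0^{2\pi}(\cosh s+\sinh s\cos\theta)^{-a}\,d\theta .
\]
For $\lambda\ge1/4$ we have $|\omega_\lambda(s)|\le\omega_{1/4}(s)\lesssim(1+s)e^{-s/2}$, and therefore $|h_r(\lambda)|\lesssim e^{-r/4}$.

The $r$-neighborhood of $Z$ lies in the thin part. So $A_r\mathbf 1_Z$ can be computed one annulus at a time, in the cylinders $\langle\beta\rangle\backslash\HH$. The spectrum of such a cylinder lies in $[1/4,\infty)$, because the positive function $u=\rho_\beta^{-1/2}$ satisfies $-\Delta u\ge u/4$. Taking adjoints proves (a).

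Now let $0\le\lambda\le1/4$, and take $0\le a\le1/2$. Differentiation under the integral and Jensen's inequality give
\[
|\omega_\lambda'(s)|\le a\,\omega_\lambda(s)\le a\,\omega_{1/4}(s)^{2a}\lesssim ae^{-as/2}\lesssim 1/s .
\]
As $0\le\omega_\lambda\le1$, it follows that $|\omega_\lambda(s)-\omega_\lambda(n)|\lesssim|s-n|/n$ for all $s\ge0$. Averaging shows that $h_n(\lambda)$ and $h_{n+1}(\lambda)$ both equal $\omega_\lambda(n)+O(1/n)$. Together with the bound for $\lambda\ge1/4$, this gives $\|A_{n+1}-A_n\|\lesssim1/n$. Summing over $T\le n\le3T$ proves (b).
\end{proof}

If $\gamma\sigma$ is disjoint from $\sigma$, its \emph{shadow} is the closed arc of $\partial\HH$ that it cuts off on the side away from $\sigma$. Write $(a,b)$ for the geodesic line with endpoints $a,b\in\partial\HH$.

\begin{lem}\label{lasso}
Let $\sigma$ have endpoints $a$ and $b$, let $\gamma\sigma$ be disjoint from $\sigma$, and let $\xi$ be an interior point of its shadow. If $\gamma$ fixes none of $a,b,\xi$, then at least one of $(a,\xi)$ and $(b,\xi)$ crosses its own image under $\gamma$.
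\end{lem}

\begin{proof}
Choose upper half-plane coordinates with $\gamma(z)=\lambda z$ and $\lambda>1$. If $\xi/p>\lambda$, then the points $p,\lambda p,\xi,\lambda\xi$ occur in this order, so $(p,\xi)$ crosses its image. We show that $\xi/p>\lambda$ for $p=a$ or for $p=b$.

If $a$ and $b$ have opposite signs, the shadow is the complement of the open interval between $\lambda a$ and $\lambda b$. We take for $p$ the endpoint with the same sign as $\xi$. Otherwise we may assume that $0<a<b$. Disjointness forces $b\le\lambda a$, so the shadow is $[\lambda a,\lambda b]$ and we take $p=a$.
\end{proof}

The interval $\xi/p>\lambda$ runs from $\gamma p$ to the attracting fixed point of $\gamma$. It is the spiral-angle of \cite[\S2.1]{Hua}, for a base point $p$ at infinity. The lemma says that every shadow is covered by spiral-angles based at the two ends of $\sigma$.

To convert gaps into a bound on measure, we use a form of Carleson's lemma on the exponential integrability of Marcinkiewicz integrals. The proof by duality follows Fefferman and Stein \cite{FS}. We write $\angle$ for the distance on the unit circle and $|E|$ for Lebesgue measure.

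\begin{lem}\label{porous}
Let $\delta\ge0$ be a continuous function on the unit circle, let $M\ge1$, and set
\[
\Phi(\theta)=\int_{\{\xi:\ \delta(\xi)/2\,\le\,\angle(\xi,\theta)\,\le\, e^M\delta(\xi)\}}\frac{d\xi}{\angle(\xi,\theta)} .
\]
Then $|\{\Phi\ge p\}|\lesssim e^{-cp/M}$ for all $p>0$.
\end{lem}

\begin{proof}
Let $E=\{\Phi\ge p\}$, and assume that $|E|>0$. Let $H$ be the Hardy--Littlewood maximal function of $\mathbf 1_E$. Integrate $\Phi$ over $E$ and exchange the integrals. For fixed $\xi$, the range of $\angle(\xi,\theta)$ is covered by $O(M)$ intervals of the form $[r,2r]$, each of which contributes $O(H(\xi))$. Hence
\[
p|E|\lesssim M\int H\lesssim M|E|\Big(1+\log\frac{2\pi}{|E|}\Big),
\]
where the last step uses $H\le1$ and the weak type inequality $|\{H>t\}|\lesssim|E|/t$. Rearranging gives the claim.
\end{proof}

We now fix $W$ and $T$ as in Theorem \ref{bs}. Put $R=T/14$ and shift time, so that $\cS_W$ consists of the simple geodesics with $\sigma([-7R,7R])\subset W$. Let
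\[
m=m_0(1+V/R),
\]
where $m_0$ is a large absolute constant. It will be chosen after $D$, and the implicit constants in the next two lemmas do not depend on it. Once $m_0$ is fixed we have $R/m\asymp T^2/(V+T)$, so our goal is the bound $Ce^{-cR/m}$. This is trivial if $m>R$. We therefore assume that
\[
m_0\le m\le R.
\]

To each $\sigma$ we attach the upper half-plane coordinates in which $\sigma(t)=ie^{-t}$, and the arcs
\[
U_-=\{|\xi|\ge e^{6R}\}\cup\{\infty\},\qquad U_+=\{|\xi|\le e^{-6R}\}
\]
around its two ends. Call $\sigma$ \emph{regular} if $\rho(\sigma(0))\ge e^{-R}$, and if no $\gamma\ne1$ with $d(\sigma(0),\gamma\sigma(0))\le3R$ has a fixed point in $U_-\cup U_+$.

\begin{lem}\label{irregular}
The family $\mathcal I$ of geodesics that are not regular satisfies $\|K[\mathcal I;-7R,7R]\|\lesssim e^{-R/8}$.
\end{lem}

\begin{proof}
We split $\mathcal I$ into three families, and bound each of them on a convenient subinterval of time.

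Let $\mathcal I_0$ consist of the geodesics with $\rho(\sigma(0))<e^{-R}$. With $r=R/2+2$ and $Z=\{\rho<e^{-r}\}$, we have $K[\mathcal I_0;0,R/2]\lesssim\mathbf 1_ZA_r$. Lemma \ref{avg}(a) gives the required bound.

Let $\mathcal I_\pm$ consist of the remaining geodesics for which some $\gamma$ as in the definition has a fixed point $p\in U_\pm$. Consider $y\in Y(x)$ for the operator $K[\mathcal I_+;0,6R]$. The ray from $\sigma(0)$ to $p$ passes within $O(1)$ of $\sigma(6R)$. So $y$ is within $O(1)$ of the point at distance $6R$ from $x$ in the direction of $p$. Moreover $d(x,\gamma x)\le3R+2$ and $\rho(x)\ge e^{-R-1}$, so by \eqref{orbit} there are $O(e^{4R})$ possibilities for $p$. Thus $K[\mathcal I_+;0,6R]1\lesssim e^{-2R}$, and by Schur's test this operator has norm $O(e^{-R})$. The same argument applies to the adjoint of $K[\mathcal I_-;-6R,0]$.
\end{proof}

In the coordinates of $\sigma$, equip $(0,\infty)$ with the measure $\nu=d\xi/\xi$, and put
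\[
I=[e^{1-R},e^{R-1}],\qquad J(\xi)=\{\xi'>0:\ |\log(\xi'/\xi)|\le e^{-2m}\}.
\]
We call $\xi\in I$
\begin{itemize}
\item a \emph{forward gap point} of $\sigma$ if no $\sigma'\in\cS_W$ with $d(\sigma'(-7R),\sigma(-7R))<2$ has $\sigma'(+\infty)\in J(\xi)$;
\item a \emph{backward gap point} of $\sigma$ if no $\sigma'\in\cS_W$ with $d(\sigma'(7R),\sigma(7R))<2$ has $\sigma'(-\infty)\in J(\xi)$.
\end{itemize}
Both sets are measurable, since their complements in $I$ are unions of intervals. The two definitions correspond to each other under inversion in the unit circle and reversal of time.

\begin{lem}\label{gaps}
If $\sigma\in\cS_W$ is regular, then either its forward gap points or its backward gap points have $\nu$-measure at least $R/4$.
\end{lem}

\begin{proof}
Say that $\sigma'\in\cS_W$ \emph{obstructs} $\xi\in I$ if it violates the definition of a forward gap point. Such a $\sigma'$ reaches height $e^{7R-2}$ and ends in $J(\xi)\subset[e^{-R},e^R]$. Therefore
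\begin{equation}\label{past}
\sigma'(-\infty)\in U_- .
\end{equation}

Let $\alpha_\xi(r)=\xi(\tanh r+i\,\mathrm{sech}\,r)$, for $r\ge0$, be the ray that leaves $\sigma$ perpendicularly and ends at $\xi$. Call $\gamma\ne1$ \emph{close} if $d(\sigma(t),\gamma\sigma(s))\le m$ for some $s,t\in[-R,R]$. A close element has $d(i,\gamma i)\le3R$. Hence there are finitely many of them, and by regularity none has a fixed point in $U_-\cup U_+$. In particular $\gamma\sigma$ is disjoint from $\sigma$, and has a shadow.

We cover $I$ by three sets:
\begin{itemize}
\item $I_1$ is the set of $\xi$ for which $\alpha_\xi([0,m])$ leaves the open $(D-1)$-neighborhood of $W$;
\item $I_2$ is the set of $\xi$ that lie in the shadow of $\gamma\sigma$ for some close $\gamma$;
\item $I_3=I\setminus(I_1\cup I_2)$.
\end{itemize}

\emph{Every point of $I_1$ is a forward gap point.} Suppose that $\sigma'$ obstructs $\xi$. Let $\xi'=\sigma'(+\infty)$ and $0\le r\le m$. Since $|\xi'-\xi|\le2\xi e^{-2m}$, the point $\alpha_\xi(r)$ is within $O(1)$ of $\xi'+i\xi e^{-r}$. Since $\sigma'$ is vertical or has Euclidean radius at least $e^{7R-2}$, the latter point is within $O(1)$ of the point $\sigma'(u)$ of the same height on the branch descending to $\xi'$. We have $u>-7R$, because $\sigma'(-7R)$ is higher than $\sigma'(u)$. Also
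\[
u+7R\le d(\sigma(-7R),\alpha_\xi(r))+O(1)\le8R+m+O(1)\le14R .
\]
Hence $\sigma'(u)\in W$, and $\alpha_\xi([0,m])$ stays within an absolute distance of $W$. We choose the integer $D$ so that $D-1$ exceeds this distance. Then $\xi\notin I_1$.

\emph{The set $I_3$ is small.} For $\xi\in I_3$ and $\eta\in[-2\xi,-\xi]$, the line $(\eta,\xi)$ crosses $\sigma$ at height $\sqrt{|\eta|\xi}\in[\xi,\sqrt2\,\xi]$, hence at a point of $\sigma([-R,R])$. For $0<r<m$, let $v(\eta,\xi,r)$ be its unit tangent vector at time $r$ after this crossing. By convexity of the distance between asymptotic rays, this vector is based within distance $1$ of $\alpha_\xi(r)$. It therefore lies over the $D$-neighborhood of $W$.

These vectors have distinct images in $T^1X$. Indeed, suppose that $v(\eta,\xi,r)=\gamma v(\eta',\xi',r')$ with $\gamma\neq1$ and $r\ge r'$. Flowing back for time $r'$, we see that $(\eta,\xi)$ crosses $\gamma\sigma([-R,R])$ at time $r-r'\in[0,m)$ after crossing $\sigma([-R,R])$. Then $\gamma$ is close and $\xi$ lies in the shadow of $\gamma\sigma$, which contradicts $\xi\notin I_2$.

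Liouville measure is a constant multiple of $(\xi-\eta)^{-2}d\eta\,d\xi\,dr$, and
\[
\int_{-2\xi}^{-\xi}\frac{d\eta}{(\xi-\eta)^2}=\frac1{6\xi}.
\]
Comparing volumes gives $m\,\nu(I_3)\lesssim V$. So $\nu(I_3)\le R/4$ if $m_0$ is large.

\emph{Most points of $I_2$ are gap points.} Distinct translates of $\sigma$ are disjoint, so any two shadows are nested or have disjoint interiors. Among the shadows given by close elements, take the maximal ones, and choose one close $\gamma$ for each. Let $G$ be the set of chosen elements. Each maximal shadow subtends an angle at least $ce^{-m}$ at $\sigma(t)$, for some integer $t$ with $|t|\le R+1$. Hence $\#G\lesssim Re^m$.

For $\gamma\in G$, let $B_\gamma$ be the union of the two fixed points of $\gamma$ and the four arcs
\[
\gamma U_-,\quad\gamma^{-1}U_-,\quad\gamma U_+,\quad\gamma^{-1}U_+ .
\]
The points $\gamma^{\pm1}i$ are at distance at least $3R$ from the half-planes spanned by $U_-$ and $U_+$. So each of the four arcs subtends an angle $O(e^{-3R})$ at $i$. It therefore meets $[e^{-R},e^R]$ in at most two intervals, of $\nu$-measure $O(e^{-2R})=O(e^{-2m})$. Discard all $\xi\in I$ for which $J(\xi)$ meets $B_\gamma$ for some $\gamma\in G$. The discarded set has $\nu$-measure $O(Re^m\cdot e^{-2m})$, which is at most $R/4$ if $m_0$ is large.

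Let $\xi\in I_2$ be a remaining point, and choose $\gamma\in G$ whose shadow contains $\xi$. The endpoints of this shadow lie in $B_\gamma$, so Lemma \ref{lasso} applies. Suppose first that $(\infty,\xi)$ crosses its image under $\gamma$. Let $(a,\xi')$ range over the connected set $U_-\times J(\xi)$. The four points $a,\xi',\gamma a,\gamma\xi'$ remain distinct, because $U_-$ contains no fixed point of $\gamma$ and $J(\xi)$ misses $U_-\cup B_\gamma$. Their cyclic order is therefore constant, and every such line $(a,\xi')$ crosses its image. None of these lines is simple, so by \eqref{past} nothing obstructs $\xi$. Thus $\xi$ is a forward gap point. If instead $(0,\xi)$ crosses its image, the same argument with $U_+$ shows that $\xi$ is a backward gap point.

Since $\nu(I)\ge R$, the gap points of the two kinds together have measure at least $R/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bs}]
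Let $\cS^+$ and $\cS^-$ be the families of $\sigma\in\cS_W$ whose forward, respectively backward, gap points have measure at least $R/4$. By Lemmas \ref{irregular} and \ref{gaps}, it suffices to bound the operators $K^\pm=K[\cS^\pm;-7R,7R]$.

Fix $x\in\HH$, and identify $\partial\HH$ with the circle of directions at $x$. Let
\[
\Sigma=\{\sigma'(+\infty):\ \sigma'\in\cS_W,\ d(x,\sigma'(-7R))<1\}.
\]
We may assume that $\Sigma$ is not empty. Let $\delta$ be the angular distance to $\Sigma$, and define $\Phi$ as in Lemma \ref{porous}, with $M=3m$.

Take $y\in Y(x)$ for the operator $K^+$. Let $\theta$ be the direction of $y$, and let $\sigma\in\cS^+$ be a geodesic witnessing $y\in Y(x)$. We work in the coordinates of $\sigma$. As $x$ is within distance $1$ of $ie^{7R}$, the angular metric on $[-e^R,e^R]$ is comparable to $e^{-7R}$ times the Euclidean metric. Also $\angle(\theta,0)\lesssim e^{-14R}$.

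Let $\xi$ be a forward gap point of $\sigma$. Then $\angle(\xi,0)\asymp e^{-7R}\xi\ge e^{-8R}$, so the ratio of $\angle(\xi,\theta)$ to $\angle(\xi,0)$ lies between $1/2$ and $2$. The set $\Sigma$ contains $0$ and misses $J(\xi)$. Hence
\[
c\,e^{-2m}\angle(\xi,\theta)\le\delta(\xi)\le2\angle(\xi,\theta).
\]
If $m_0$ is large, $\xi$ therefore lies in the domain of the integral defining $\Phi(\theta)$. On $I$, angular measure divided by $\angle(\xi,\theta)$ is comparable to $\nu$. We conclude that $\Phi(\theta)\gtrsim R$.

By Lemma \ref{porous}, the directions of the points of $Y(x)$ lie in a set of measure $O(e^{-cR/m})$. Since $Y(x)\subset B(x,14R+2)$, we get $K^+1\lesssim e^{-cR/m}$. The same argument, run from the other end of the geodesics, gives $(K^-)^*1\lesssim e^{-cR/m}$. Schur's test completes the proof.
\end{proof}

\section{Counting closed geodesics}

Closed geodesics are detected by the diagonal values $K_L(x,x)$, whereas Corollary \ref{global} controls averages. Passing directly from one to the other costs a factor of $g$, and would only give the threshold $\sqrt{g\log g}$. In this section we avoid that loss by applying Theorem \ref{bs} to small sets $W$.

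\subsection{The spreading of simple geodesics}

A simple geodesic of length $T$ is unlikely to stay in a set of area much less than $T^2$. We deduce that its endpoint is spread over an area of order at least $T^2$.

\begin{lem}\label{stop}
Let $T$ exceed a large absolute constant, let $f\ge0$ be in $L^2(X)$, and let $\mu>0$. Put
\[
W=\{z:\ A_nf(z)>\mu\text{ for some integer }n\in[T,5T/2]\},
\]
and define $V$ and $\cS_W$ as in Theorem \ref{bs}. Then $V\lesssim\mu^{-2}\|f\|_2^2$ and
\[
K_{2T}f\le K[\cS_W;0,T]\,K_Tf+C\mu .
\]
\end{lem}

\begin{proof}
If $d(z,z')<D$, then $A_{n+D}f(z')\gtrsim A_nf(z)$. So $f^*\gtrsim\mu$ on the $D$-neighborhood of $W$, and the bound on $V$ follows from Lemma \ref{avg}(b).

By \eqref{sub} we have $K[\cS_W;0,2T]\le K[\cS_W;0,T]\,K_T$. It remains to show that
\[
K[\cS\setminus\cS_W;0,2T]f(x)\lesssim\mu .
\]
For each $y\in Y(x)$, choose a witnessing geodesic $\sigma$ and a time $t=t(y)\in[0,T]$ with $\sigma(t)\notin W$. Let $Q_y$ be the arc of directions at $x$ of radius $e^{-t}$, centered at the direction of $y$. Let $5Q_y$ be the concentric arc of five times the radius.

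Suppose that $y'\in Y(x)$ has its direction in $5Q_y$. The points at distance $t$ from $x$ towards $y$ and towards $y'$ are within $O(1)$ of each other and of $\sigma(t)$. So all such $y'$ lie in a ball $B(\sigma(t),n)$, where $n=2T-t+O(1)$ is an integer in $[T,5T/2]$. As $\sigma(t)\notin W$, the integral of $f$ over this ball is $O(e^{2T-t}\mu)$.

By the Vitali covering lemma, there are disjoint arcs $Q_{y_j}$ such that the arcs $5Q_{y_j}$ contain the directions of all points of $Y(x)$. Therefore
\[
e^{-2T}\int_{Y(x)}f\lesssim\mu\sum_je^{-t(y_j)}\le\pi\mu.\qedhere
\]
\end{proof}

\begin{lem}\label{nash}
There is an absolute constant $T_1\ge1$ such that, for all $T\ge T_1$ and all $f\ge0$ in $L^2(X)$,
\[
\|K_{2T}f\|_2\le\frac19\|f\|_2+\frac CT\|f\|_1 .
\]
\end{lem}

\begin{proof}
Assume that $f\ne0$, and put $u=K_{2T}f$ and $q=\|f\|_1/\|f\|_2$. Apply Lemma \ref{stop} with $\mu=\kappa^2\|f\|_2^2/\|f\|_1$, where $\kappa>0$. We obtain $V\lesssim\kappa^{-4}q^2$ and
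\[
u\le\min(u,C\mu)+K[\cS_W;0,T]\,K_Tf .
\]
The first term has $L^2$ norm at most $(C\mu\|u\|_1)^{1/2}\lesssim\kappa\|f\|_2$. Fix $\kappa$ so that this norm is at most $\|f\|_2/18$.

By Theorem \ref{bs}, the second term has norm at most $Ce^{-cT^2/(V+T)}\|f\|_2$. For a large enough $T_1$, this is at most $\|f\|_2/18$ whenever $T\ge T_1\max(1,q)$. In the remaining case $T_1\le T<T_1q$, we simply have
\[
\|u\|_2\lesssim\|f\|_2\le T_1\|f\|_1/T.\qedhere
\]
\end{proof}

\begin{lem}\label{diag}
For all $L\ge3$ and $x\in X$,
\[
K_L(x,x)\lesssim\left(\frac1{L^2}+\frac1{L^4\rho(x)}\right)\exp\left(-\frac{cL^2}{g+L}\right).
\]
\end{lem}

\begin{proof}
Let $f_T=K_T(x,\cdot)$. We have $\|f_T\|_1\lesssim1$, and $\|f_T\|_\infty\lesssim1/\rho(x)$ by \eqref{orbit}. Hence $\|f_T\|_2\lesssim\rho(x)^{-1/2}$ for every $T$.

By \eqref{sub} and symmetry, $f_{3T}\le K_{2T}f_T$. Lemma \ref{nash} then shows that $b(T)=T\|f_T\|_2$ satisfies
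\[
b(3T)\le\tfrac13b(T)+C\qquad(T\ge T_1).
\]
Iterating from the range $[T_1,3T_1)$, and using the trivial bound below that range, we obtain $b(T)\lesssim1+T^{-1}\rho(x)^{-1/2}$ for all $T\ge1$.

Finally, take $T=L/3$. Two applications of \eqref{sub} give
\[
K_L(x,x)\le\langle f_T,K_Tf_T\rangle\le\|K_T\|\,\frac{b(T)^2}{T^2},
\]
and Corollary \ref{global} finishes the proof.
\end{proof}

\subsection{The main theorem}

We also need a lower bound for the total number of closed geodesics. The effective prime geodesic theorems of \cite{DS,WX} depend on the systole, so we prove the following in the next subsection.

\begin{lem}\label{lower}
If $L\ge3\log g+C$, then $N(X,L)\gtrsim e^L/L$.
\end{lem}

\begin{thm}\label{main}
There are absolute constants $C,c>0$ such that every closed orientable hyperbolic surface $X$ of genus $g$ satisfies
\begin{align}
N_s(X,L)&\le C\,\frac{g\,e^L}{L^3}\exp\left(-\frac{cL^2}{g+L}\right)&&(L\ge1),\label{abs}\\
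N_s(X,L)&\le C\,\frac g{L^2}\exp\left(-\frac{cL^2}{g+L}\right)N(X,L)&&(L>0).\label{ratio}
\end{align}
In particular, for each $\varepsilon>0$ there is a constant $C_\varepsilon$, depending only on $\varepsilon$, such that $N_s(X,L)\le\varepsilon N(X,L)$ whenever $L\ge C_\varepsilon\sqrt g$.
\end{thm}

\begin{proof}
For $L\ge3$, let $n(L)$ be the number of oriented simple closed geodesics with length in $(L-1,L]$. Each of them corresponds to the conjugacy class of a primitive element $\gamma$ which is not short, and whose axis $\sigma$ is simple.

Let $x$ be within distance $1/2$ of this axis. Parametrize $\sigma$ so that the foot of the perpendicular from $x$ is at time $(L-\ell\gamma)/2$. Then $d(x,\sigma(0))<1$ and $d(\gamma x,\sigma(L))<1$, so $\gamma$ contributes $e^{-L}$ to $K_L(x,x)$. Furthermore, $\rho(x)\ge e^{-L}$ by \eqref{loop}. Modulo $\langle\gamma\rangle$, these points $x$ fill an area of $2\,\ell\gamma\sinh\frac12\gtrsim L$. Unfolding the integral over each conjugacy class, and then using Lemma \ref{diag} and \eqref{thin}, we find that
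\[
Le^{-L}\,n(L)\lesssim\int_{\{\rho\ge e^{-L}\}}K_L(x,x)\,dx\lesssim\frac g{L^2}\exp\left(-\frac{cL^2}{g+L}\right).
\]
That is, $n(L)\lesssim gF(L)$, where $F(L)=e^LL^{-3}\exp(-cL^2/(g+L))$.

We may assume that $c\le1/4$. The derivative of $L^2/(g+L)$ lies in $[0,1]$, so
\[
F(L-j)\le(1+j)^3e^{-3j/4}F(L)\qquad(0\le j\le L-1),
\]
and $F(L)\gtrsim1$ for $L\ge1$. Also $N(X,3)\lesssim g$, by the collar theorem and the bound $(g-1)e^{L+6}$ of \cite[Lemma 6.6.4]{Bus} for closed geodesics that are not iterates of short ones. Adding $N(X,3)$ to the sum of $n(L-j)$ over the integers $0\le j\le L-3$ proves \eqref{abs}.

Let $C_0$ be a large absolute constant. For $L\ge C_0\sqrt g$, inequality \eqref{ratio} follows from \eqref{abs} and Lemma \ref{lower}. For $L<C_0\sqrt g$, it follows from $N_s\le N$ after enlarging $C$.
\end{proof}

\subsection{Trace formula calculations}

We use the following form of Selberg's theory (see \cite[Chapters 1, 7 and 10]{Iwa}). Let $\varphi$ be smooth, even and compactly supported, and set
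\[
\hat\varphi(r)=\int_{\mathbb R}\varphi(u)e^{iru}\,du,\qquad
k(d)=-\frac1{\sqrt2\,\pi}\int_d^\infty\frac{\varphi'(u)\,du}{\sqrt{\cosh u-\cosh d}} .
\]
If $(u_j)$ is an orthonormal basis of Laplace eigenfunctions on $X$, with eigenvalues $\frac14+r_j^2$, then
\begin{equation}\label{pre}
\sum_{\gamma\in\Gamma}k(d(x,\gamma x))=\sum_j\hat\varphi(r_j)\,|u_j(x)|^2 .
\end{equation}
For $\gamma$ primitive and $n\ge1$, the integral over $X$ of the terms conjugate to $\gamma^n$ is
\begin{equation}\label{orbital}
\frac{\ell\gamma\;\varphi(n\,\ell\gamma)}{2\sinh(n\,\ell\gamma/2)} .
\end{equation}
Our test function is of the kind used by Fortier Bourque and Petri \cite{FP} and by Wu and Xue \cite{WX}. To remove the dependence on the systole, we integrate \eqref{pre} over only part of $X$.

\begin{proof}[Proof of Lemma \ref{lower}]
Fix a smooth even function $\psi\ge0$, supported in $[-\frac12,\frac12]$, with $\int\psi=1$ and $\hat\psi\ge0$ on $\mathbb R$. Put $L_0=L-\frac12$ and $\varphi=\varphi_0+\varphi_1$, where
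\[
\varphi_0=2\psi,\qquad\varphi_1(u)=\psi(u-L_0)+\psi(u+L_0).
\]
Then $\hat\varphi(r)=2(1+\cos L_0r)\hat\psi(r)$ is non-negative for real and for imaginary $r$, and $\hat\varphi(i/2)\gtrsim e^{L/2}$. Keep only the constant eigenfunction in \eqref{pre}, and integrate over $\Omega=\{\rho\ge e^{-L/2}\}$. By \eqref{thin}, this set has at least half the area of $X$. Hence
\begin{equation}\label{pos}
e^{L/2}\lesssim\int_\Omega\sum_{\gamma\in\Gamma}k(d(x,\gamma x))\,dx .
\end{equation}

Write $k=k_0+k_1$, corresponding to $\varphi_0$ and $\varphi_1$. The function $k_0$ is bounded and vanishes for $d\ge\frac12$. By \eqref{orbit} and \eqref{thin}, it contributes $O(gL)$ to \eqref{pos}.

The function $k_1$ vanishes for $d\ge L$. For $u\ge d'=\max(d,L-1)$ we have $\cosh u-\cosh d\ge(u-d')\sinh(L-1)$, and so $|k_1|\lesssim e^{-L/2}$. We divide its contribution into three parts.

The identity contributes $O(ge^{-L/2})$.

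For the powers of a short element $\beta$, unfold to $\langle\beta\rangle\backslash\HH$. Points over $\Omega$ have $\rho_\beta\ge e^{-L/2}$. The number of $n\ne0$ with $d(x,\beta^nx)\le L$ is at most $e^{L/2}/\rho_\beta(x)$, and is zero if $\rho_\beta(x)>e^{L/2}$. By \eqref{cyl}, these terms contribute $O(L)$. The total over all short geodesics is $O(gL)$.

Every other element is a power $\gamma^n$, with $n\ge1$, of a primitive $\gamma$ that is not short. By \eqref{loop}, its term vanishes outside $\Omega$. So its conjugacy class contributes exactly \eqref{orbital}, with $\varphi_1$ in place of $\varphi$. This is $O(Le^{-L/2})$, and it vanishes unless $n\,\ell\gamma\in[L-1,L]$. As $\ell\gamma>1$, that happens for at most one $n$, and only if $\ell\gamma\le L$.

Altogether,
\[
e^{L/2}\lesssim gL+Le^{-L/2}N(X,L).
\]
For $L\ge3\log g+C$, the term $gL$ can be absorbed into the left side.
\end{proof}

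\section{Discussion}

Below the birthday threshold, \eqref{abs} says that $N_s(X,L)\lesssim ge^L/L^3$. This is best possible. The extremal examples are assembled from pieces of genus about $L^2$, the smallest size at which the theorem allows a definite proportion of the geodesics of length $L$ to be simple.

\begin{prop}
For $2\le L\le c\sqrt g$, we have
\[
\max_X N_s(X,L)\asymp\frac{g\,e^L}{L^3},
\]
where $X$ ranges over the closed orientable hyperbolic surfaces of genus $g$.
\end{prop}

\begin{proof}
Only the lower bound remains to be shown. Let $V_{h,n}(x_1,\dots,x_n)$ be the Weil--Petersson volume of the moduli space of genus $h$ surfaces with geodesic boundary lengths $x_1,\dots,x_n$, and let $V_{h,n}$ be its value at $0$. For $n\le4$, we use the estimates
\[
1-\frac Ch\sum_ix_i^2\le\frac{V_{h,n}(x_1,\dots,x_n)}{V_{h,n}}\prod_i\frac{x_i/2}{\sinh(x_i/2)}\le1,
\qquad
\frac{V_{h,2}}{V_{h-1,4}}=1+O\Big(\frac1h\Big),
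\]
which go back to \cite{MP} and \cite{Mir13} and are stated in this form in \cite[\S2]{WX}.

Take $h=\lceil C_1L^2\rceil$ with $C_1$ large, and consider surfaces of genus $h$ with two boundary components of length $1$. By Mirzakhani's integration formula \cite{Mir07}, the average number of unoriented non-separating simple closed geodesics with length in $[L-1,L]$ is
\[
\frac1{2V_{h,2}(1,1)}\int_{L-1}^LV_{h-1,4}(1,1,t,t)\,t\,dt\gtrsim\frac{e^L}L .
\]
Choose a surface $P$ with at least this many. If $c$ is small, then $k=\lfloor(g-1)/h\rfloor\gtrsim g/L^2$. Glue $k$ copies of $P$ in a cycle. If $g-1-kh>0$, insert one more piece of that genus with two boundary components of length $1$. The resulting closed surface has genus $g$, and $N_s(X,L)\gtrsim ke^L/L$.
\end{proof}

We have not determined the best constant $c$ in Theorem \ref{main}. Crofton's formula suggests that a random geodesic of length $L$ should have about $L^2/(4\pi^2g)$ self-intersections. It is therefore natural to ask whether
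\[
\limsup_{g\to\infty}\ \sup_X\ \frac{N_s(X,t\sqrt g)}{N(X,t\sqrt g)}=e^{-t^2/4\pi^2}
\]
for every $t>0$. Our argument gives an upper bound $Ce^{-ct^2}$ of this shape, but it loses constant factors at each step.

\end{document}
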